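# Edge Universality without Independence or Invariance

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Tracy–Widom law for real symmetric and complex Hermitian random matrices with density proportional to $e^{-NU(H)}$, where $U$ is any function of the matrix with bounded Hessian. Besides a Poincaré inequality and a bounded spectral width, we assume one inequality at one macroscopic scale: $\nabla U(H)$ must be nearly scalar on the span of the top $\theta N$ eigenvectors. The inequality is sharp up to a numerical constant, and a microscopic form of it is necessary. Consequently, the edge statistics of uniformly convex invariant ensembles are stable under small non-invariant perturbations of the Hamiltonian. We also obtain edge universality for correlated Wigner matrices with no decay of correlations.

## 1. Introduction

In the picture that goes back to Wigner, the local eigenvalue statistics of a large random matrix remember nothing about the matrix except its symmetry class. At the spectral edge the predicted laws are those found by Tracy and Widom [TW] for the Gaussian ensembles. The prediction does not refer to the way the matrix is generated, but its proofs do.

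For independent entries, edge universality was established in [Sos, EYY, LeY]. For invariant ensembles it was proved with orthogonal polynomials [DG], tridiagonal models [KRV] and transport maps [BFG]. Bourgade, Erdős and Yau [BEY] treated beta ensembles and generalized Wigner matrices by a common local argument, fed by a separate rigidity theorem for each family.

Both families have since been enlarged. The first now includes deformed Wigner matrices [LS], Gaussian divisible matrices [LaY], matrices with decaying correlations [AEKS], and sample covariance matrices with independent columns [CL]. The second includes perturbative multi-matrix models whose interaction is a trace of noncommutative polynomials [FG]. Bourgade and Huang [BH] recently reduced universality to the verification of microscopic loop equations, with the local law as the main input. All these results draw either on an explicit formula or expansion for the eigenvalue density, or on a local law that comes from some form of independence.

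Here we consider matrices with a density proportional to $e^{-NU(H)}$ and assume no structure of $U$. In this generality a condition on the Hessian of $U$, even uniform convexity, cannot imply the Tracy–Widom law. Indeed, adding a deterministic matrix of rank one to the GUE changes neither the Hessian nor the limiting density, and it can change the edge statistics [Pe]. Some information on eigenvectors has to enter.

Our main result, Theorem 2.2, shows that very little is needed. It is enough that a single observable, the force $\nabla U(H)$, be nearly constant on one macroscopic spectral subspace. The statement resembles an $\varepsilon$-regularity theorem in elliptic theory: smallness at one scale gives the square root law and then the Tracy–Widom law. Since the hypothesis involves operator norms only up to errors of order one, it can be checked without a local law. We do so for two new classes of ensembles in Theorems 2.4 and 2.5. The idea that quantum unique ergodicity can drive eigenvalue universality appeared, with a different mechanism, in work on band matrices [BEYY2].

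The proof has three parts.

First, integrating out the eigenvectors gives a log-gas with a many-body potential. Its curvature is the Hessian of $U$ minus the squared off-diagonal elements of the force in the eigenbasis. We bound these elements optimally by rotating the top $\theta N$ eigenvectors while the others are frozen. This is a matrix version of the local measures of [BEY]. The use of the Bakry–Émery criterion for integrals over a compact group is familiar from [CGM].

Second, we squeeze the gaps of this log-gas between the gaps of two Gaussian ensembles. We drive both systems by the same Brownian motions, as in [BEYY1]. That Dyson Brownian motion preserves the order of gaps is known [MV]; see [AH] for Brownian bridges. We need a quantitative version, which comes from the relation between monotonicity and $L^1$ contraction [CT]. It shows that a strict ordering of macroscopic densities forces an ordering of the individual gaps.

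Third, gaps determine the edge only up to a random shift. We show that the shift is deterministic by an improved Poincaré inequality. Its proof uses Hörmander's $L^2$ duality, in the spirit of [BC].

*Convention.* Constants $C,c>0$ do not depend on $N$, and $N$ is large. A random variable $\mathcal E=\mathcal E_N$ is *negligible* if $\mathbb E|\mathcal E|^p=O(N^{-p'})$ for all $p,p'\ge1$. The letter $\mathcal E$ denotes a nonnegative negligible variable, which may vary. An event holds *with overwhelming probability* (w.o.p.) if the indicator of its complement is negligible. We write $\|\cdot\|$, $\|\cdot\|_2$, $\|\cdot\|_1$ for the operator, Hilbert–Schmidt and trace norms, and $\operatorname{tr}=N^{-1}\operatorname{Tr}$.

## 2. Main results

### 2.1. Edge universality at a regular edge

Let $\mathcal M_N$ be the space of $N\times N$ real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$) matrices, with inner product $\langle X,Y\rangle=\operatorname{Tr}XY$. Let $H\in\mathcal M_N$ have the law
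$$Z^{-1}e^{-NU(H)}\,dH, \tag{2.1}$$
where $U=U_N$ is smooth. Denote the eigenvalues of $H$ by $\lambda_1>\dots>\lambda_N$ and the unit eigenvectors by $u_i$. Set
$$A=\nabla U(H),\qquad P_k=\sum_{i\le k}u_iu_i^* .$$
We assume that, at every point and for every $X\in\mathcal M_N$,
$$|\nabla^2U(X,X)|\le L\|X\|_2^2 . \tag{2.2}$$
No bound on higher derivatives is required. We also assume that, for all locally Lipschitz $F$,
$$\operatorname{Var}F(H)\le \frac{C_0}{N}\,\mathbb E\|\nabla F(H)\|_2^2,\qquad\text{and that}\qquad \mathbb E(\lambda_1-\lambda_N)\le C_0. \tag{2.3}$$
Here $L$ and $C_0$ are arbitrary constants independent of $N$.

**Definition 2.1.** The upper edge is *regular* if there are constants $\theta\in(0,1)$ and $\kappa,\delta>0$, independent of $N$, with
$$\kappa(\delta+L\kappa)\le\frac{\theta}{100}, \tag{2.4}$$
such that for $k=\lceil\theta N\rceil$, with overwhelming probability,
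$$\lambda_1-\lambda_k\le\kappa,\qquad \min_{a\in\mathbb R}\|P_k(A-a)P_k\|\le\delta . \tag{2.5}$$

At a square root edge $\kappa\asymp\theta^{2/3}$. The condition then asks that $\delta$ be small compared with $\theta^{1/3}$, for one small $\theta$. For comparison, a bounded matrix compressed to a uniformly random subspace of dimension $\theta N$ is scalar up to $O(\theta^{1/2})$.

Let $\xi^{(n)}_1>\dots>\xi^{(n)}_n$ be the eigenvalues of the $n\times n$ GOE or GUE, that is, of (2.1) in dimension $n$ with $U=\frac\beta4\operatorname{Tr}H^2$. The Airy process $(\mathfrak a_i)_{i\ge1}$ is the limit in law of $n^{2/3}(\xi_i^{(n)}-2)$, and $\mathfrak a_1$ has the Tracy–Widom law. Define
$$\sigma_N=\frac{N^{2/3}\,\mathbb E(\lambda_1-\lambda_2)}{\mathbb E(\mathfrak a_1-\mathfrak a_2)},\qquad E_N=\mathbb E\lambda_1-\sigma_NN^{-2/3}\,\mathbb E\mathfrak a_1 .$$

**Theorem 2.2 (Edge universality).** *Assume (2.2), (2.3), and that the upper edge is regular. Then $\sigma_N$ is bounded away from $0$ and $\infty$, and for every fixed $m$,*
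$$\Big(\sigma_N^{-1}N^{2/3}(\lambda_i-E_N)\Big)_{i\le m}\longrightarrow(\mathfrak a_i)_{i\le m}\quad\text{in law.} \tag{2.6}$$

*Remark.* The number $1/100$ cannot be replaced by a large constant. Let $H=G+vv^*$, with $G$ a GUE matrix and $v$ a deterministic unit vector. Then (2.2) and (2.3) hold, and $A=H-vv^*$. The spectral measure of $H$ at $v$ converges to $\rho_{\rm sc}(x)(2-x)^{-1}dx$, where $\rho_{\rm sc}$ is the semicircle density. So $\|P_kv\|^2\asymp\theta^{1/3}$, and (2.5) holds with $\kappa(\delta+L\kappa)\le C\theta$ for all small $\theta$. Yet the limit law is not Tracy–Widom [Pe].

The Poincaré inequality cannot be dropped either. Adding an independent scalar Gaussian of variance $1/N$ to $G$ preserves the other hypotheses and makes $\lambda_1$ asymptotically Gaussian.

The threshold $\theta^{1/3}=(k/N)^{1/3}$ becomes $N^{-1/3}$ for bounded $k$. On that scale, smallness of the force in the eigenbasis is necessary.

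**Theorem 2.3 (A converse).** *Assume only (2.2). Suppose that $\big(N^{2/3}(\lambda_i-\lambda_{i+1})\big)_{i\ge1}$ converges in law to $\big(\sigma(\mathfrak a_i-\mathfrak a_{i+1})\big)_{i\ge1}$ for a constant $\sigma>0$. Then $N^{1/3}u_i^*Au_j\to0$ in probability for all fixed $i\ne j$.*

Our method needs a density, so it does not cover the discrete entries allowed in [BEY]. It gives no rate of convergence, and the constants in (2.6) are specified only through expectations.

### 2.2. Edge universality near the invariant ensembles

Call a function on $\mathcal M_N$ invariant if it depends only on the eigenvalues.

**Theorem 2.4 (Stability of the Tracy–Widom law).** *For every $L\ge1$ there is $\varepsilon>0$ with the following property. Let $U=U_0+U_1$, where $U_0$ is smooth and invariant with $L^{-1}\le\nabla^2U_0\le L$, and $U_1$ is any smooth function with*
$$-\varepsilon\le\nabla^2U_1\le\varepsilon,\qquad \min_{a\in\mathbb R}\|\mathbb E\nabla U_1(H)-a\|\le\varepsilon . \tag{2.7}$$
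*Then (2.6) holds.*

Such a perturbation may depend on all entries in any way, and its relative entropy may be of order $N^2$. The second condition in (2.7) excludes spikes. It holds automatically in the following cases.

1. $H$ is any centered random matrix whose Hessian $\nabla^2U$ is within $\varepsilon$ of that of the GOE or GUE. Here $\mathbb E\nabla U_1=\mathbb EA-\frac\beta2\mathbb EH=0$.
2. $U_0$ and $U_1$ are even.
3. $U_1$ is invariant under conjugation by signed permutation matrices. A real symmetric example is $U=\operatorname{Tr}V(H)+\frac{\varepsilon}{N}\sum_{i,j}\varphi(\sqrt Nh_{ij})$, with $L^{-1}\le V''\le L$, $\varphi$ even and $|\varphi''|\le1$.

### 2.3. Edge universality of correlated Wigner matrices

The second application has no small parameter. Let
$$H=H_0+N^{-1/2}\sum_\alpha\zeta_\alpha B_\alpha,$$
with deterministic $H_0,B_\alpha\in\mathcal M_N$, under the following assumptions.

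**(A)** $\|H_0\|\le L$, and $(B_\alpha)$ is a basis of $\mathcal M_N$ with $L^{-1}\sum t_\alpha^2\le\|\sum t_\alpha B_\alpha\|_2^2\le L\sum t_\alpha^2$ for all real $t_\alpha$.

**(B)** The $\zeta_\alpha$ are independent real variables with mean $0$ and variance $1$. They have smooth densities $e^{-\phi_\alpha}$ with $|\phi_\alpha''|\le L$, and their Poincaré constants are at most $L$.

Put $\mathcal S[X]=N^{-1}\sum_\alpha B_\alpha XB_\alpha$. For $\operatorname{Im}z>0$, let $M(z)$ be the solution with negative imaginary part of the matrix Dyson equation
$$M(z)^{-1}=z-H_0-\mathcal S[M(z)]. \tag{2.8}$$
Then $\operatorname{tr}M(z)=\int(z-x)^{-1}\varrho(dx)$ for a probability measure $\varrho$. Let $E_+=\max\operatorname{supp}\varrho$. We exclude spikes by the usual assumption [AEKS]:

**(C)** $\|M(z)\|\le L$ whenever $|\operatorname{Re}z-E_+|\le1/L$.

**Theorem 2.5 (Edge universality without decay of correlations).** *Under* (A), (B) *and* (C), *the convergence (2.6) holds.*

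Every Gaussian matrix with bounded mean, whose covariance lies between $1/(LN)$ and $L/N$ as a quadratic form, satisfies (A) and (B). If $\mathbb EH=0$ and $\mathbb EH^2=I$, then $M$ is scalar and (C) is automatic. These conditions are the direct analogues of the two variance conditions defining generalized Wigner matrices. Unlike in [AEKS], the correlations need not decay or be summable.

## 3. The effective log-gas

A *log-gas* of $n$ particles is a random configuration $x_1>\dots>x_n$ with density proportional to $\prod_{i<j}(x_i-x_j)^\beta e^{-W(x)}$, where $W$ is a smooth symmetric function on $\mathbb R^n$. Its *curvatures* are
$$c_{ij}=\frac{\partial_iW-\partial_jW}{x_i-x_j},\qquad c_i=c_{i,i+1}.$$
For example, $s\xi^{(n)}$ has constant curvature $\beta n/(2s^2)$.

Define $q_{\rm sc}$ by $\int_{q_{\rm sc}(s)}^2\rho_{\rm sc}=s$. We will use that, for all $j\le n$ and $t>0$,
$$\mathbb P\Big(n^{2/3}\big|\xi_j^{(n)}-q_{\rm sc}(j/n)\big|>t\Big)\le Ce^{-ct}. \tag{3.1}$$
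Indeed, these variables form a tight family. This follows from the Airy limit when $\min(j,n-j)$ is bounded, from [Gus, OR] when it diverges and is at most $n^{1/10}$, and from the rigidity theorem of [BEY] otherwise. Each $\xi^{(n)}_j$ has a log-concave law by Prékopa's theorem, and a tight family of log-concave laws has uniform exponential tails.

Write $H=O\Lambda O^*$, where $\Lambda=\operatorname{diag}(\lambda)$ and $O$ has columns $u_i$. We give $(\lambda,O)$ the density proportional to $\prod_{i<j}(\lambda_i-\lambda_j)^\beta e^{-NU(O\Lambda O^*)}$ with respect to Lebesgue and Haar measure. Then $\lambda$ is a log-gas with
$$W(\lambda)=-\log\int e^{-NU(O\Lambda O^*)}\,dO,\qquad \partial_iW=N\,\mathbb E_\lambda A_{ii}.$$
Here $\mathbb E_\lambda$ is the conditional expectation given $\lambda$, and $X_{ii}=u_i^*Xu_i$. The matrices
$$E_{ij}=(u_iu_j^*+u_ju_i^*)/\sqrt2,\qquad i<j,$$
are orthonormal. Set $w_{ij}=N\,\mathbb E_\lambda\langle A,E_{ij}\rangle^2$.

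**Lemma 3.1.** *For every smooth map $\Xi:\mathcal M_N\to\mathcal M_N$, evaluated at $H$, and all $i<j$,*
$$\mathbb E_\lambda(\Xi_{ii}-\Xi_{jj})=(\lambda_i-\lambda_j)\,\mathbb E_\lambda\Big[\langle D\Xi[E_{ij}],E_{ij}\rangle-N\langle A,E_{ij}\rangle\langle\Xi,E_{ij}\rangle\Big]. \tag{3.2}$$
*In particular, the curvatures of $\lambda$ are*
$$c_{ij}=N\,\mathbb E_\lambda\nabla^2U(E_{ij},E_{ij})-Nw_{ij}\le LN. \tag{3.3}$$

*Proof.* Rotate $u_i,u_j$ by $\dot u_i=u_j$, $\dot u_j=-u_i$. Then $\dot H=\sqrt2(\lambda_i-\lambda_j)E_{ij}$ and $\dot E_{ij}=\sqrt2(u_ju_j^*-u_iu_i^*)$. By invariance of Haar measure, the derivative of $\langle\Xi,E_{ij}\rangle e^{-NU}$ has integral zero. This is (3.2). The choice $\Xi=\nabla U$ gives (3.3). ∎

The next lemma is our comparison tool. For a configuration $x$ and $j\ne i,i+1$, put
$$\pi_{ij}(x)=(x_i-x_j)(x_{i+1}-x_j)>0,$$
with $\pi_{ij}(x)=\infty$ if $x$ has no particle $j$.

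**Lemma 3.2 (Comparison of gaps).** *Let $x$ be a log-gas of $m$ particles with gaps $g_i=x_i-x_{i+1}$ and curvatures $c_i\le K$, where $K\ge0$ is a constant. Let $z$ be a log-gas of $n\ge m$ particles with potential $\widetilde W$, gaps $h_i$ and curvatures $\tilde c_i$, such that $|z|+|\nabla\widetilde W(z)|$ is integrable. Set*
$$\mathcal I=\{i<m:h_i>g_i\},\qquad \Gamma_i=\sum_{j\le n,\ j\ne i,i+1}\Big(\frac1{\pi_{ij}(z)}-\frac1{\pi_{ij}(x)}\Big)_+ .$$
*For every $\tau>0$ there is a coupling of $x$ and $z$ such that*
$$\mathbb E\sum_{i\in\mathcal I}h_i\,(\beta\Gamma_i+\tilde c_i-K)\le\tau. \tag{3.4}$$

For log-gases depending on $N$, we write $z\preceq x$ if $\sum_{i<m}(h_i-g_i)_+$ is negligible in some coupling. Suppose that all moments of $z_1-z_n$ are bounded in $N$. Taking $\tau=e^{-N}$ in (3.4) and using Hölder's inequality, we get the criterion
$$\min_{i<m}(\beta\Gamma_i+\tilde c_i-K)\ge cN-\mathcal E\ \text{ in every coupling}\quad\Longrightarrow\quad z\preceq x. \tag{3.5}$$
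By (3.3), it applies to $x=\lambda$ and a Gaussian gas of curvature at least $2LN$. Thus (2.2) alone implies
$$\sigma_0\,\xi^{(N)}\preceq\lambda,\qquad \sigma_0=(4L)^{-1/2}. \tag{3.6}$$

The following three propositions are stated under the hypotheses of Theorem 2.2.

**Proposition 3.3 (Thermalization).** *For all $i<j\le k$ we have*
$$w_{ij}\le C+\mathcal E,\qquad c_{ij}\ge-\frac{N\theta}{8\kappa^2}-\mathcal E, \tag{3.7}$$
*with $\mathcal E$ independent of $i,j$. Moreover,*
$$\mathbb E(\lambda_1-\lambda_j)^2\le C(j/N)^{4/3},\qquad j\le k/2. \tag{3.8}$$

**Proposition 3.4 (Universality of the gaps).** *Every subsequence has a further subsequence along which $\big(N^{2/3}(\lambda_i-\lambda_{i+1})\big)_{i\ge1}$ converges in law to $\big(\sigma(\mathfrak a_i-\mathfrak a_{i+1})\big)_{i\ge1}$, for some constant $\sigma\in(0,\infty)$.*

**Proposition 3.5 (Location of the edge).** *Let $\bar\lambda_j=j^{-1}\sum_{i\le j}\lambda_i$. Then $\operatorname{Var}\bar\lambda_j\le CN^{-4/3}j^{-2/3}$ for all $j\le N$.*

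*Proof of Theorem 2.2.* Work along a subsequence given by Proposition 3.4. By (3.8), the expectations of the rescaled gaps converge as well, so $\sigma_N\to\sigma$. Let $\bar{\mathfrak a}_j=j^{-1}\sum_{i\le j}\mathfrak a_i$. For fixed $j$, jointly in $i$,
$$N^{2/3}\big[(\lambda_i-\mathbb E\lambda_1)-(\bar\lambda_j-\mathbb E\bar\lambda_j)\big]\longrightarrow\sigma\big[(\mathfrak a_i-\mathbb E\mathfrak a_1)-(\bar{\mathfrak a}_j-\mathbb E\bar{\mathfrak a}_j)\big],$$
because the left side involves only finitely many gaps and their expectations.

By Proposition 3.5, $N^{2/3}(\bar\lambda_j-\mathbb E\bar\lambda_j)$ has variance at most $Cj^{-2/3}$. The GOE and GUE satisfy our hypotheses, with $\delta\le\kappa\le C\theta^{2/3}$ and $\theta$ small. So the same proposition gives $\operatorname{Var}\bar{\mathfrak a}_j\le Cj^{-2/3}$. Letting $j\to\infty$ proves (2.6) along the subsequence. Since every subsequence contains such a subsequence, the theorem follows. ∎

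In Sections 4 and 5 we deduce Theorems 2.4 and 2.5. Lemma 3.2 and the three propositions are proved in Sections 6–9, and Theorem 2.3 in Appendix A.

## 4. Perturbations of invariant ensembles: proof of Theorem 2.4

In this section constants depend only on $L$. Take $\varepsilon\le1/(2L)$, so that $(2L)^{-1}\le\nabla^2U\le2L$. The Bakry–Émery criterion [BGL] gives the Poincaré inequality in (2.3) and Gaussian concentration.

Let $B=\nabla U_1(H)-a$, with $a$ as in (2.7). For each unit vector $v$, the function $v^*Bv$ of $H$ is $\varepsilon$-Lipschitz. A union bound over a net of the sphere therefore gives
$$\mathbb P(\|B\|>C\varepsilon t)\le e^{-Nt^2},\qquad t\ge1. \tag{4.1}$$
By invariance, $\nabla U_0(H)=\sum_i\alpha_iu_iu_i^*$ with $\alpha_i=\alpha_i(\lambda)$. Lemma 3.1 applied to $U_0$ shows that
$$\alpha_i-\alpha_j=(\lambda_i-\lambda_j)\nabla^2U_0(E_{ij},E_{ij}). \tag{4.2}$$

Let $h_i=\lambda_i-\lambda_{i+1}$ and $e_i=\mathbb E_\lambda B_{ii}$. Since $\partial_iW=N(\alpha_i+a+e_i)$, formulas (3.3) and (4.2) give
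$$h_iw_{i,i+1}\le\varepsilon h_i+e_{i+1}-e_i .$$
The sum over $i$ telescopes. By (4.1),
$$\mathbb E\sum_ih_iw_{i,i+1}\le C\varepsilon\big(1+\mathbb E(\lambda_1-\lambda_N)\big).$$

Apply Lemma 3.2 with $z=\lambda$, and with $x$ the Gaussian gas of $N$ particles with curvature $K=N/(4L)$. We have $\tilde c_i-K\ge N\big((4L)^{-1}-w_{i,i+1}\big)$. Hence (3.4) bounds $\mathbb E\sum_{\mathcal I}h_i$ by $4L\,\mathbb E\sum_ih_iw_{i,i+1}+4L\tau/N$. Letting $\tau\to0$ and using (3.1), we obtain
$$\mathbb E(\lambda_1-\lambda_j)\le C(j/N)^{2/3}+C\varepsilon\big(1+\mathbb E(\lambda_1-\lambda_N)\big).$$
For small $\varepsilon$, the case $j=N$ gives the second bound in (2.3).

Now take $j=k$ and $\varepsilon\le\theta^{2/3}$. By concentration, $\lambda_1-\lambda_k\le\kappa:=C\theta^{2/3}$ w.o.p. By (4.1) and (4.2), the second bound in (2.5) holds with $\delta=L\kappa+C\varepsilon$. Thus $\kappa(\delta+2L\kappa)\le C\theta^{4/3}$, which is at most $\theta/100$ for a small $\theta=\theta(L)$. Theorem 2.2 applies. ∎

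## 5. Correlated Wigner matrices: proof of Theorem 2.5

Constants again depend only on $L$. Let $(\widetilde B_\alpha)$ be the basis dual to $(B_\alpha)$. Then
$$U(H)=\frac1N\sum_\alpha\phi_\alpha\big(\sqrt N\langle\widetilde B_\alpha,H-H_0\rangle\big),\qquad A=\frac1{\sqrt N}\sum_\alpha\phi_\alpha'(\zeta_\alpha)\widetilde B_\alpha .$$
So (2.2) holds with $L^2$ in place of $L$, and the Poincaré inequality follows by tensorization.

Integration by parts gives $\mathbb E\phi_\alpha'=0$, $\mathbb E\zeta_\alpha\phi_\alpha'=1$ and $\mathbb E\phi_\alpha'^2\le L$. Therefore the covariances of $H$ and $A$ are at most $C/N$. The sum $\sum_\alpha\widetilde B_\alpha XB_\alpha$ does not depend on the basis, and computing it in the standard one gives
$$\mathbb E[AX(H-H_0)]=\tfrac\beta2\operatorname{tr}X+O(\|X\|/N). \tag{5.1}$$
Likewise, (A) implies
$$c\operatorname{tr}X\le\mathcal S[X]\le C\operatorname{tr}X\qquad\text{for }X\ge0. \tag{5.2}$$

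We use two known results.

*(i) Square root law* [AEKS, Section 4]. Under (5.2), (C) and $\|H_0\|\le L$, the measure $\varrho$ has density comparable to $\sqrt y$ at $E_+-y$, for $0<y\le c$.

*(ii) Intrinsic freeness* [BBvH, BvH]. Let $X=X_0+\sum_\alpha Z_\alpha$ be self-adjoint, of dimension $N$ or $2N$. Suppose that $X_0$ is deterministic and bounded, that the $Z_\alpha$ are independent and centered with $\|Z_\alpha\|\le N^{-1/3}$, and that the covariance of $X$ is at most $C/N$ as a quadratic form. Write $X=X_0+\sum_p\omega_pX_p$ with real, centered, orthonormal random variables $\omega_p$, and set
$$X_{\rm free}=X_0\otimes1+\sum_pX_p\otimes(l_p+l_p^*),$$
where the $l_p$ are free creation operators, $l_p^*l_{p'}=\delta_{pp'}$. Then for every fixed $\eta>0$, the spectrum of $X$ lies w.o.p. within $\eta$ of that of $X_{\rm free}$. Also, the mean spectral distribution of $X$ and the spectral distribution of $X_{\rm free}$ have a difference tending weakly to zero.

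The $\zeta_\alpha$ have uniform exponential tails. So (ii) applies to matrices that are affine in $(H,A)$, after a truncation at $|\zeta_\alpha|\le N^{1/10}$ that changes means and covariances negligibly.

Expand $H=H_0+\sum_p\omega_pH_p$ and $A=\sum_p\omega_pA_p$ in a common orthonormal system, and put $\mathsf S=\sum_pH_p\otimes l_p$, $\mathsf R=\sum_pA_p\otimes l_p$. The free versions of $H$ and $A$ are
$$\mathsf h=H_0+\mathsf S+\mathsf S^*,\qquad \mathsf a=\mathsf R+\mathsf R^* .$$
For a matrix $X$ we have $\mathsf S^*X\mathsf S=\mathcal S[X]$, and $\mathsf R^*X\mathsf S$ equals the left side of (5.1). Also $\|\mathsf S\|+\|\mathsf R\|\le C$. The operator $\mathsf h$ has spectral distribution $\varrho$ and spectrum $\operatorname{supp}\varrho$. In particular, (ii) and concentration give the second bound in (2.3).

**Lemma 5.1.** *There is a real number $a_0=O(1)$ such that, for every fixed $\kappa\in(0,1)$ and large $N$,*
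$$\pm(\mathsf a-a_0)\le C\kappa^{-5/4}(E_++\kappa-\mathsf h)^2 .$$

*Proof.* Let $M=\lim_{z\downarrow E_+}M(z)$. By (C) and (2.8), $c\le M\le C$. Define $\mathcal TX=\mathcal S[MXM]$.

For real $z>E_+$, differentiating (2.8) shows that $Y_z=-M(z)^{-1}M'(z)M(z)^{-1}\ge0$ solves $Y_z=I+\mathcal S[M(z)Y_zM(z)]$. By (i), $\operatorname{tr}Y_z\to\infty$ as $z\downarrow E_+$. A limit point $Y$ of $Y_z/\operatorname{tr}Y_z$ therefore satisfies $\mathcal TY=Y$, and $c\le Y\le C$ by (5.2).

If $t_-Y\le X\le t_+Y$, apply (5.2) to $M(X-t_-Y)M$ and $M(t_+Y-X)M$. This shows that $\mathcal TX$ obeys such bounds with a subinterval of $[t_-,t_+]$ that is shorter by a factor $1-c$. Consequently, for every $X$ with $c\le X\le C$,
$$\|\mathcal T^nX-t_XY\|\le Ce^{-cn},\qquad t_X\asymp1. \tag{5.3}$$

Let $\mathsf K=M\mathsf S$. Then $\mathsf K^*X\mathsf K=\mathcal TX$, and (2.8) gives the factorization, familiar from [Leh],
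$$E_+-\mathsf h=(1-\mathsf K)^*M^{-1}(1-\mathsf K).$$
Write $(\cdot,\cdot)$ for the inner product of vectors. Since $\mathsf K^*Y\mathsf K=Y$, every vector $\varphi$ satisfies
$$\big((1-\mathsf K)\varphi,Y(1-\mathsf K)\varphi\big)=2\operatorname{Re}\big(\varphi,Y(1-\mathsf K)\varphi\big). \tag{5.4}$$

Take $\psi$ with $\|(E_++\kappa-\mathsf h)\psi\|\le\kappa$. Then $\|\psi\|\le1$ and $\|(E_+-\mathsf h)\psi\|\le\kappa$. Define $\chi$ by $(1-\mathsf K)\psi=MY\chi$. The factorization gives
$$\|\chi\|\le C\kappa^{1/2},\qquad \|(1-\mathsf K^*)Y\chi\|\le\kappa .$$
By (5.4) with $\varphi=\chi$, it follows that $\|\chi-\mathsf K\chi\|\le C\kappa^{3/4}$.

Consider $\ell(X)=\operatorname{Re}(\psi,X\chi)$. We have
$$\ell(\mathcal TX)=\operatorname{Re}(\mathsf K\psi,X\mathsf K\chi)=\ell(X)+O(\kappa^{3/4}\|X\|).$$
Apply this to $\mathcal T^nX-t_XY$ and sum over $n$ using (5.3). This yields $\ell(X)=t_X\ell(Y)+O(\kappa^{3/4})$. By (5.4) with $\varphi=\psi$, we have $\ell(YMY)=O(\kappa)$. Hence $\ell(Y)=O(\kappa^{3/4})$, and then $\ell(I)=O(\kappa^{3/4})$.

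Finally, $\psi=M\mathsf S\psi+MYM\mathsf S\chi+O(\kappa^{3/4})$. By (5.1),
$$(\psi,\mathsf a\psi)=2\operatorname{Re}(\psi,\mathsf R^*\psi)=\beta\operatorname{tr}(M)\|\psi\|^2+\beta\operatorname{tr}(MYM)\,\ell(I)+O(\kappa^{3/4}+N^{-1}).$$
The lemma follows by homogeneity, with $a_0=\beta\operatorname{tr}M$. ∎

We transfer this inequality to $H$. Put $z=E_++\kappa$ and $s_0=c\kappa^{5/4}$, and consider
$$X_s=\begin{pmatrix}s(A-a_0)&z-H\\ z-H&-I\end{pmatrix},\qquad |s|\le s_0 .$$
For small $c$, the Schur complement of its free version is $(z-\mathsf h)^2+s(\mathsf a-a_0)\ge\kappa^2/2$. So the free version has an inverse of norm at most $C\kappa^{-2}$. By (ii) and a finite net in $s$, w.o.p. all the $X_s$ are invertible.

Then $(z-H)^2+s(A-a_0)$ is invertible for $|s|\le s_0$, and it is positive by continuity from $s=0$. Thus
$$\pm(A-a_0)\le C\kappa^{-5/4}(z-H)^2\qquad\text{w.o.p.}$$
By (i), (ii) and concentration, with $\theta=c\kappa^{3/2}$ and $\kappa$ small we have w.o.p.
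$$E_+-\tfrac34\kappa\le\lambda_k\le\lambda_1\le E_++\tfrac14\kappa .$$
Hence (2.5) holds with $\delta=C\kappa^{3/4}$. Since $\kappa(\delta+L^2\kappa)\le C\kappa^{7/4}\le\theta/100$ for small $\kappa$, the edge is regular and Theorem 2.2 applies. ∎

## 6. Comparison of gaps: proof of Lemma 3.2

Run the dynamics
$$dx_i=\sqrt2\,dB_i+\Big(\beta\sum_{j\ne i}\frac1{x_i-x_j}-\partial_iW(x)\Big)dt,$$
and the corresponding dynamics for $z$, each started in equilibrium. Use the same Brownian motions $B_i$ for $i\le m$. The coefficients are smooth in the open chamber, the reversible measures are finite, and the walls have zero capacity because $\beta\ge1$. So both equations have global strong solutions, which are stationary and have no collisions.

The interaction contributes $\beta F_i(x)$ to the drift of $g_i$, where
$$F_i(x)=\frac2{g_i}-g_i\sum_{j\ne i,i+1}\frac1{\pi_{ij}(x)}.$$
These functions have two monotonicity properties. First, $F_i$ is increasing in every gap other than $g_i$. Second, their sum
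$$\sum_{i<m}F_i(x)=\sum_{j>1}\frac1{x_1-x_j}+\sum_{j<m}\frac1{x_j-x_m}$$
is decreasing in every gap.

The noise cancels in $h_i-g_i$. Hence $\Psi=\sum_{i<m}(h_i-g_i)_+$ is locally Lipschitz in time, and almost everywhere
$$\dot\Psi=\sum_{i\in\mathcal I}\big[\beta F_i(z)-\beta F_i(x)-\tilde c_ih_i+c_ig_i\big].$$

Let $y$ be a configuration of $m$ particles with gaps $\max(g_i,h_i)$. For $i\notin\mathcal I$, the first property gives $F_i(y)\ge F_i(x)$. Together with the second, this yields
$$\sum_{i\in\mathcal I}[F_i(y)-F_i(x)]\le\sum_{i<m}[F_i(y)-F_i(x)]\le0 .$$
For $i\in\mathcal I$, the $i$-th gap of $y$ is $h_i$, and $\pi_{ij}(y)\ge\max(\pi_{ij}(x),\pi_{ij}(z))$ for all $j\le n$. Therefore
$$F_i(z)-F_i(y)=-h_i\sum_j\Big(\frac1{\pi_{ij}(z)}-\frac1{\pi_{ij}(y)}\Big)\le-h_i\Gamma_i .$$
Since $c_ig_i\le Kh_i$ on $\mathcal I$, we conclude that
$$\dot\Psi\le-\sum_{i\in\mathcal I}h_i(\beta\Gamma_i+\tilde c_i-K).$$

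The negative part of this sum is integrable by assumption. Integrate over $[0,t_0]$ and take expectations, using $\Psi(t_0)\ge0$. The law of $(x,z)$ at a uniform time in $[0,t_0]$ is then a coupling for which the left side of (3.4) is at most $\mathbb E(z_1-z_n)/t_0$. Choose $t_0$ large. ∎

## 7. Local measures on the eigenvectors: proof of Proposition 3.3

In Sections 7–9 we assume the hypotheses of Theorem 2.2. After a shift of $H$ by a scalar, we may assume $\mathbb E\lambda_1=0$.

The Poincaré inequality gives exponential concentration of Lipschitz functions on the scale $N^{-1/2}$. So all moments of $\|H\|$ are bounded, and
$$\max_i|\lambda_i-\mathbb E\lambda_i|\le N^{-1/4}\quad\text{w.o.p.} \tag{7.1}$$
Since $\mathbb EA=0$ and $\nabla U$ is $L$-Lipschitz, we also have
$$\|A\|_2\le C\sqrt N(1+\|H\|). \tag{7.2}$$
Let $\mathcal G$ be the event (2.5), and set $b=2(\delta+L\kappa)\le\theta/(50\kappa)$.

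**Step 1: conditioning.** Let $\mathbb G=SO(k)$ for $\beta=1$ and $\mathbb G=SU(k)$ for $\beta=2$. By invariance of Haar measure we may write $O=O_0(Q\oplus I)$, where $(O_0,Q)$, given $\lambda$, has density proportional to $e^{-NU(H)}$ with respect to the product of the Haar measures. We condition on $(\lambda,O_0)$.

Let $V$ be the matrix of the first $k$ columns of $O_0$, so that $VV^*=P_k$. For $X\in\mathcal M_k$ put
$$H(X)=V(\lambda_k+X)V^*+\sum_{i>k}\lambda_iu_iu_i^*,\qquad X_Q=Q\operatorname{diag}(\lambda_i-\lambda_k)_{i\le k}\,Q^* .$$
Then $H=H(X_Q)$. Define
$$\Phi(X)=U(H(X))-a_0\operatorname{Tr}X+\frac L2\|X\|_2^2,\qquad a_0=\frac1k\operatorname{Tr}V^*\nabla U(H(0))V .$$
We have $0\le\nabla^2\Phi\le2L$. The last two terms of $\Phi(X_Q)$ do not depend on $Q$, so the conditional law of $Q$ is $\nu\propto e^{-N\Phi(X_Q)}dQ$.

Call $Q$ *good* if $\mathcal G$ holds for $H(X_Q)$. Assume for now that a good $Q$ exists. Then $0\le X_Q\le\kappa$ for all $Q$. By (2.2) and the Cauchy–Schwarz inequality,
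$$\big|k^{-1}\operatorname{Tr}V^*AV-a_0\big|\le Lk^{-1/2}\|X_Q\|_2\le L\kappa .$$
At a good $Q$, the minimizer $a$ in (2.5) thus satisfies $|a-a_0|\le\delta+L\kappa$. Since $\nabla\Phi(X_Q)=V^*AV-a_0+LX_Q$, we obtain
$$\|\nabla\Phi(X_Q)\|\le b\qquad\text{for good }Q. \tag{7.3}$$

**Step 2: truncation.** We need this bound at every $Q$, so we replace $\Phi$ by
$$\widetilde\Phi(X)=\inf_{Y\in\mathcal M_k}\big[\Phi(X-Y)+b\|Y\|_1\big]\le\Phi(X).$$
By convexity and (7.3), $\widetilde\Phi(X_Q)=\Phi(X_Q)$ for good $Q$. In particular $\widetilde\Phi$ is finite. It is convex and $b$-Lipschitz for the trace norm. Also, $\widetilde\Phi(X)-L\|X\|_2^2$ is concave, as an infimum of concave functions.

Consequently $\nabla\widetilde\Phi$ is $2L$-Lipschitz, $\|\nabla\widetilde\Phi\|\le b$ everywhere, and $\nabla\widetilde\Phi(X_Q)=\nabla\Phi(X_Q)$ for good $Q$. Let $\tilde\nu\propto e^{-N\widetilde\Phi(X_Q)}dQ$.

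**Step 3: concentration on the group.** In the Hilbert–Schmidt metric, $\mathbb G$ has Ricci curvature at least $(k-2)/4$ [AGZ, Appendix F]. Along a geodesic $e^{t\Omega}Q$ with $\|\Omega\|_2=1$, the matrix $X=X_Q$ satisfies
$$\|\dot X\|_2=\|[\Omega,X]\|_2\le2\kappa,\qquad \|\ddot X\|_1=\|[\Omega,[\Omega,X]]\|_1\le4\kappa .$$
As $\widetilde\Phi$ is convex, the second derivative of $N\widetilde\Phi(X)$ along the geodesic is at least $-4Nb\kappa\ge-0.08k$. The Bakry–Émery criterion, applied after mollifying $\widetilde\Phi$, gives
$$\operatorname{Var}_{\tilde\nu}F\le\frac8k\int|\nabla F|^2\,d\tilde\nu . \tag{7.4}$$

Fix $i<j\le k$. Let $e=(e_ie_j^*+e_je_i^*)/\sqrt2$, where the $e_i$ are the coordinate vectors, and consider
$$F(Q)=\langle\nabla\widetilde\Phi(X_Q),QeQ^*\rangle .$$
For good $Q$ it equals $\langle A,E_{ij}\rangle$. It is bounded by $\sqrt2b$, and its Lipschitz constant is at most $4L\kappa+2b\le4b$. Changing the signs of column $i$ and of a column other than $i,j$ preserves $\tilde\nu$ and changes the sign of $F$. So $F$ has mean zero, and (7.4) gives
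$$\int F^2\,d\tilde\nu\le\frac{128b^2}{k}. \tag{7.5}$$

**Step 4: removal of the truncation.** The map $\nabla\Phi-\nabla\widetilde\Phi$ is $4L$-Lipschitz and vanishes at $X_Q$ for good $Q$. Its Hilbert–Schmidt norm is therefore at most $C\sqrt k$ at every $X_Q$. Applying (7.4) to $f=(d\nu/d\tilde\nu)^{1/2}$, we get
$$\operatorname{Var}_{\tilde\nu}f\le\frac2k\int\Big|\nabla\log\frac{d\nu}{d\tilde\nu}\Big|^2d\nu\le CN^2\nu(\mathcal G^c).$$
Since $\int f^2d\tilde\nu=1$, we have $\int(f-1)^2d\tilde\nu\le2\operatorname{Var}_{\tilde\nu}f$. The total variation distance between $\nu$ and $\tilde\nu$ is thus at most $CN\nu(\mathcal G^c)^{1/2}$. With (7.5), this yields
$$\int\langle A,E_{ij}\rangle^2\,\mathbf 1_{\mathcal G}\,d\nu\le\frac{128b^2}k+CN\nu(\mathcal G^c)^{1/2}.$$
This bound is trivial if there is no good $Q$.

Averaging over $O_0$ gives
$$w_{ij}\le\frac{128b^2}\theta+CN^2\big(\mathbb E_\lambda\mathbf 1_{\mathcal G^c}\big)^{1/2}+N\,\mathbb E_\lambda\big[\|A\|_2^2\mathbf 1_{\mathcal G^c}\big].$$
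The last two terms are negligible, by (7.2) and the regularity assumption. By (2.4),
$$L+\frac{128b^2}\theta\le\Big(\frac1{100}+\frac{128}{2500}\Big)\frac\theta{\kappa^2}\le\frac\theta{8\kappa^2}.$$
Now (3.7) follows from (3.3).

**Step 5: the a priori bound.** Apply (3.5) with $z=\lambda$, and with $x=s\xi^{(m)}$, where $m=\lfloor k/2\rfloor$. Choose $s\asymp1$ so that $x$ has curvature $K=N\theta/(8\kappa^2)$. On $\mathcal G$, the particles $m<j\le k$ alone give $\Gamma_i\ge N\theta/(2\kappa^2)$. By (3.7),
$$\beta\Gamma_i+\tilde c_i-K\ge\frac{N\theta}{4\kappa^2}-\mathcal E .$$
Hence $\lambda\preceq s\xi^{(m)}$, and (3.8) follows from (3.1). ∎

## 8. Universality of the gaps: proof of Proposition 3.4

### 8.1. The square root law

For $s\in(0,1]$ and $i=\lceil sN\rceil$, put $q_N(s)=\mathbb E\lambda_i$ and $\alpha_N(s)=\mathbb EA_{ii}$. Set $q_N(0)=0$. The $q_N$ are monotone and uniformly bounded, and the $\alpha_N$ are bounded in $L^2(0,1)$ by (7.2). We pass to a subsequence along which $q_N\to q$ pointwise and $\alpha_N\to\alpha$ weakly.

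By (3.6) and (3.8),
$$q(s)-q(t)\ge\sigma_0\big(q_{\rm sc}(s)-q_{\rm sc}(t)\big)\ \ (s<t),\qquad |q(s)|\le Cs^{2/3}\ \ (s<\theta/2). \tag{8.1}$$
So the image of Lebesgue measure under $q$ has a bounded density $\rho$. It vanishes on $(0,\infty)$, and $\int_{-y}^0\rho\ge cy^{3/2}$ for small $y$.

**Lemma 8.1.** *There is $\sigma\in(0,\infty)$ such that $q$ is $C^1$ on an interval $(0,s_0)$ and $q'(s)/q_{\rm sc}'(s)\to\sigma$ as $s\downarrow0$.*

*Proof.* We adapt the quadratic equation for equilibrium measures [DKM] to a Lipschitz force. By (3.3) and (3.7),
$$|\alpha_N(s)-\alpha_N(t)|\le C|q_N(s)-q_N(t)|+o(1)$$
uniformly for $s,t\in(0,\theta)$. Hence $\alpha=v\circ q$ almost everywhere on $(0,\theta)$, for a Lipschitz function $v$ on $\mathbb R$.

For $f(x)=(z-x)^{-1}$ with $\operatorname{Im}z>0$, integration by parts gives the loop equation
$$N\,\mathbb E\sum_if(\lambda_i)A_{ii}=\mathbb E\sum_if'(\lambda_i)+\beta\,\mathbb E\sum_{i<j}f(\lambda_i)f(\lambda_j).$$
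Divide by $N^2$ and use (7.1) and (7.2). In the limit, $G(z)=\int_0^1(z-q(s))^{-1}ds$ satisfies
$$\frac\beta2G(z)^2=\int_0^1\frac{\alpha(s)}{z-q(s)}\,ds .$$
For real $x$, completing the square gives
$$\frac\beta2\Big(G(z)-\frac{v(x)}\beta\Big)^2=\frac{v(x)^2}{2\beta}-\int_0^1\frac{v(x)-\alpha(s)}{z-q(s)}\,ds .$$

Let $|x|<|q(\theta)|/2$ and $z=x+\mathrm i\eta$. The integrand is bounded by $C(1+|\alpha(s)|)$, uniformly in $x$ and $\eta$. As $\eta\downarrow0$, the right side therefore tends to $-D(x)$, where
$$D(x)=\int_0^1\frac{v(x)-\alpha(s)}{x-q(s)}\,ds-\frac{v(x)^2}{2\beta}$$
is real and continuous. By Stieltjes inversion, $\frac{\beta\pi^2}2\rho^2=D_+$ near $0$.

Since $0$ is the right endpoint of the support of $\rho$, we must have $D(0)=0$. Letting $x\downarrow0$ in the equation for $G$ then gives $\int_0^1|q(s)|^{-1}ds=v(0)/\beta$. Subtracting $D(0)$ from $D(x)$ and using this identity, we find
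$$D(x)=-\frac{(v(x)-v(0))^2}{2\beta}-x\int_0^1\frac{v(x)-\alpha(s)}{x-q(s)}\,\frac{ds}{|q(s)|}.$$
By dominated convergence, $D(x)=-(d+o(1))x$ as $x\to0$, for a constant $d$. The bound $\int_{-y}^0\rho\ge cy^{3/2}$ forces $d>0$. So $\rho$ is continuous near $0$, and $\rho(-y)\sim\pi^{-1}\sigma^{-3/2}\sqrt y$ for some $\sigma>0$. The lemma follows from $q'=-1/\rho(q)$ and $\rho_{\rm sc}(2-y)\sim\pi^{-1}\sqrt y$. ∎

### 8.2. From densities to individual gaps

**Lemma 8.2.** *In the setting of (3.5), let $m=\lfloor\vartheta N\rfloor$ with $\vartheta\in(0,1]$ fixed. Suppose $K\le CN$ and $\min_{i<m}\tilde c_i\ge-CN-\mathcal E$. Let $r$ be strictly decreasing and Hölder continuous of order $2/3$ on $[0,\vartheta]$, and let $\varepsilon\in(0,1)$. Suppose that w.o.p., uniformly in $i<j\le m$,*
$$z_i-z_j\le r(\tfrac iN)-r(\tfrac jN)+o(1),\qquad x_i-x_j\ge(1+\varepsilon)\big(r(\tfrac iN)-r(\tfrac jN)\big)-o(1).$$
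*Then $z\preceq x$.*

*Proof.* Fix a small $\eta>0$. For each $i<m$ there are at least $\eta N/2$ indices $j\le m$ with $\eta N\le|i-j|\le2\eta N$. For these, $d=|r(i/N)-r(j/N)|$ is bounded below uniformly in $N$ and is at most $C\eta^{2/3}$. Moreover, w.o.p.,
$$\pi_{ij}(z)\le d^2+o(1),\qquad \pi_{ij}(x)\ge(1+\varepsilon)^2d^2-o(1).$$
Hence $\Gamma_i\ge c\,\varepsilon\eta^{-1/3}N$ for all $i<m$, w.o.p., with $c$ independent of $\eta$. For small $\eta$ this dominates $K$ and $\tilde c_i$, so (3.5) applies. ∎

### 8.3. The two barriers

*Upper barrier.* Fix $\sigma<\sigma'<\sigma''$. Let $\gamma(s)=(3\pi s/2)^{2/3}$, so that $|q_{\rm sc}'(s)|\sim\gamma'(s)$ as $s\downarrow0$. We have $|q_{\rm sc}'|\ge\gamma'$ on $(0,1)$, because
$$\frac d{ds}|q_{\rm sc}'(s)|^{-3}=\frac{3q_{\rm sc}(s)}{4\pi^2}\le\frac3{2\pi^2}=\frac d{ds}\gamma'(s)^{-3}.$$
By Lemma 8.1, choose $\vartheta<\theta$ with $|q'|\le\sigma'\gamma'$ on $(0,\vartheta]$. Put $m=\lfloor\vartheta N\rfloor$ and
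$$z=\lambda,\qquad x=\sigma''\vartheta^{2/3}\xi^{(m)},\qquad r(s)=\sigma'\vartheta^{2/3}q_{\rm sc}(s/\vartheta).$$
Then $|r'|\ge\sigma'\gamma'\ge|q'|$. The monotone functions $q_N$ converge uniformly on $[0,\vartheta]$, since $q$ is continuous there. The hypotheses of Lemma 8.2 now follow from (7.1), (3.1) and (3.7). We obtain
$$\lambda\preceq\sigma''\vartheta^{2/3}\xi^{(m)}. \tag{8.2}$$

*Lower barrier.* Now fix $0<\sigma''<\sigma'<\sigma$, and choose $s_1>0$ with $|q'|\ge\sigma'|q_{\rm sc}'|$ on $(0,s_1]$. Let $T$ be a smooth function on $\mathbb R$, affine near $\pm\infty$, such that

- $0<T'\le\sigma''$ everywhere;
- $T'=\sigma''$ in a neighborhood of $[2,\infty)$;
- $T'\le\sigma_0\sigma''/\sigma'$ on $(-\infty,q_{\rm sc}(s_1)]$.

Put $z_i=T(\xi_i^{(N)})$, $x=\lambda$ and $r=T\circ q_{\rm sc}$. Splitting intervals at $s_1$ and using (8.1), we get
$$q(s)-q(t)\ge\frac{\sigma'}{\sigma''}\big(r(s)-r(t)\big)\qquad\text{for all }s<t .$$
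The same holds for $q_N$ up to a uniform $o(1)$, as one sees on a finite grid using the monotonicity of $q_N$ and the continuity of $r$.

It remains to bound the curvature of $z$. We change variables as in [Shc]. Let $S=T^{-1}$ and $R(y,y')=\log\int_0^1S'(ty+(1-t)y')\,dt$. Then $z$ is a log-gas with
$$\widetilde W(z)=\frac{\beta N}4\sum_iS(z_i)^2-\sum_i\log S'(z_i)-\beta\sum_{i<j}R(z_i,z_j).$$
So $\partial_i\widetilde W$ is the value at $y=z_i$ of the function
$$\frac{\beta N}2S(y)S'(y)-\frac{S''(y)}{S'(y)}-\beta\sum_j\partial_1R(y,z_j)+\beta\,\partial_1R(y,y).$$
This function is $CN$-Lipschitz, since $S''$ has compact support and $R$ has bounded second derivatives. Hence $|\tilde c_i|\le CN$. Lemma 8.2, with $\vartheta=1$ and $K=LN$, gives
$$T(\xi^{(N)})\preceq\lambda. \tag{8.3}$$

In both (8.2) and (8.3), the top gaps of the reference gas, multiplied by $N^{2/3}$, converge in law to $\sigma''(\mathfrak a_i-\mathfrak a_{i+1})$. Let $\sigma''$ tend to $\sigma$, from above in (8.2) and from below in (8.3). Then the expectation of every bounded increasing Lipschitz function of finitely many rescaled gaps of $\lambda$ converges to its value for $\sigma(\mathfrak a_i-\mathfrak a_{i+1})$. This implies convergence in law. ∎

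## 9. Location of the edge: proof of Proposition 3.5

Let $\mathcal L=\Delta-N\langle\nabla U,\nabla\rangle$ on $\mathcal M_N$. For $\phi\in C_c^\infty$, Bochner's formula and the Poincaré inequality give
$$\mathbb E(\mathcal L\phi)^2=\mathbb E\|\nabla^2\phi\|_{\rm HS}^2+N\,\mathbb E\nabla^2U(\nabla\phi,\nabla\phi),\qquad N\,\mathbb E\|\nabla\phi\|_2^2\le C_0\,\mathbb E(\mathcal L\phi)^2 .$$
Here $\|\cdot\|_{\rm HS}$ is the Hilbert–Schmidt norm of an operator on $\mathcal M_N$. With (2.2), it follows that
$$\mathbb E\|\nabla^2\phi\|_{\rm HS}^2+N\,\mathbb E\|\nabla\phi\|_2^2\le C\,\mathbb E(\mathcal L\phi)^2 . \tag{9.1}$$

Let $j\le k/4$ and $F=\bar\lambda_j-\bar\lambda_{2j}$. This function is Lipschitz, and almost everywhere
$$\nabla F=\frac1{2j^2}\sum_{i\le j<l\le2j}(u_iu_i^*-u_lu_l^*).$$
We integrate by parts and then apply (3.2) with $\Xi=\nabla\phi$:
$$-\mathbb E[F\mathcal L\phi]=\mathbb E\langle\nabla F,\nabla\phi\rangle=\frac1{2j^2}\,\mathbb E\sum_{i\le j<l\le2j}(\lambda_i-\lambda_l)\Big[\nabla^2\phi(E_{il},E_{il})-N\langle A,E_{il}\rangle\langle\nabla\phi,E_{il}\rangle\Big].$$
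The $E_{il}$ are orthonormal. So the Cauchy–Schwarz inequality, (9.1) and Proposition 3.3 give
$$|\mathbb E[F\mathcal L\phi]|^2\le\frac C{j^4}\,\mathbb E\Big[\sum_{i\le j<l\le2j}(\lambda_i-\lambda_l)^2(1+w_{il})\Big]\,\mathbb E(\mathcal L\phi)^2\le\frac C{j^2}\Big(\frac jN\Big)^{4/3}\mathbb E(\mathcal L\phi)^2 .$$
The operator $\mathcal L$ is essentially self-adjoint on $C_c^\infty$ [BGL, Section 3.2], and its kernel consists of the constants. The functions $\mathcal L\phi$ are therefore dense among the centered functions in $L^2$. We conclude that
$$\operatorname{Var}(\bar\lambda_j-\bar\lambda_{2j})\le CN^{-4/3}j^{-2/3},\qquad j\le k/4 .$$
For $j>k/4$, the Poincaré inequality directly gives $\operatorname{Var}\bar\lambda_j\le C_0/(Nj)\le CN^{-2}$. Summing the standard deviations along $j,2j,4j,\dots$ completes the proof. ∎

## Appendix A. Proof of Theorem 2.3

Let $x=N^{2/3}\lambda$ and fix $i<j$. Let $\varphi\ge0$ be a smooth function of the first $j$ gaps of $x$, with compact support in $(0,\infty)^j$. Integration by parts in the direction $\partial_{x_i}-\partial_{x_j}$ gives
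$$N^{-4/3}\,\mathbb E\big[\varphi\,(x_i-x_j)c_{ij}\big]=\mathbb E\Big[(\partial_{x_i}-\partial_{x_j})\varphi+\frac{2\beta\varphi}{x_i-x_j}-\beta\varphi\sum_{l\ne i,j}\frac{x_i-x_j}{(x_i-x_l)(x_j-x_l)}\Big], \tag{A.1}$$
where $c_{ij}$ is the curvature of $\lambda$.

On the support of $\varphi$ we have $x_j-x_l\ge c$ for $l>j$. By (3.6) and (3.1), the terms with $l>n>j$ contribute at most
$$C\sum_{l>n}\mathbb E\max(c,x_j-x_l)^{-2}\le C\sum_{l>n}l^{-4/3}+o(1).$$
The other terms are bounded continuous functions of finitely many gaps. So the right side of (A.1) has a limit that depends only on the limit law of the gaps.

The Gaussian gas $\sigma\xi^{(N)}$ has the same limit law, and for it the left side of (A.1) is $O(N^{-1/3})$. The limit is therefore zero. By (3.3),
$$N^{2/3}\,\mathbb E\big[\varphi\,(x_i-x_j)\langle A,E_{ij}\rangle^2\big]\longrightarrow0 .$$
The first $j$ gaps are tight in $(0,\infty)^j$, so $N^{1/3}\operatorname{Re}(u_i^*Au_j)\to0$ in probability. For $\beta=2$ the phase of $u_i$ is uniform given $H$, so the imaginary part has the same law as the real part. ∎
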